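\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lb}{\mathcal{L}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\ke}{\mathsf{k}}
\newcommand{\BSU}{\mathrm{BSU}}
\newcommand{\ty}[1]{\langle #1\rangle}

\title{\bf Scalar curvature and K--area\\ without spin structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
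\maketitle

\begin{abstract}
Gromov's K--area inequality bounds the K--area of a closed spin manifold with
$\scal\geq 1$ by a dimensional constant. We show that the inequality is false
without the spin condition. In the first part we glue weighted projective planes
to obtain closed $4$--manifolds with $\scal>1$ and arbitrarily large K--area. In
the second part we pass to bordism classes and prove that a closed oriented
manifold of dimension $n\geq 5$ which admits positive scalar curvature satisfies
a K--area inequality if and only if its universal covering is spin. The same
method gives metrics with $\scal>1$ and arbitrarily large stable $2$--systole on
a manifold with $b_2=1$ whose top rational cohomology is generated in degree two.
\end{abstract}

\section*{Introduction}
Positive scalar curvature is expected to make a manifold small in two of its
dimensions. Index theory turns this into a statement about vector bundles. For a
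Hermitian bundle $\E$ with Hermitian connection on a closed Riemannian manifold
$M_g=(M^n,g)$, let $\|R^\E\|_g$ be the maximum of the operator norm of
$R^\E(v\wedge w)$ over orthonormal vectors $v,w$. If $M$ is connected, oriented
and of even dimension, the \emph{K--area} is
\[
\ke(M_g):=\sup\frac{1}{\|R^\E\|_g},
\]
where $\E$ runs through the bundles with a nonzero Chern number. In odd
dimensions one takes the supremum of the K--areas of $M_g\times S^1$ over all
lengths of the circle. Gromov introduced this invariant in \cite{Gr96} and proved
for spin manifolds the \emph{K--area inequality}
\begin{equation}\label{karea}
\min\scal_g\cdot\ke(M_g)\leq c(n).
\end{equation}
Neither factor on the left refers to a spin structure. The question whether
(\ref{karea}) holds without one goes back to \cite[\S 5]{Gr96} (see also
\cite{Gr23}, where the invariant is called K--cowaist), and to our knowledge it
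has remained open in every dimension $n\geq 4$.

The known results point to a positive answer. There are versions of
(\ref{karea}) on spin$^c$ manifolds if the scalar curvature dominates the
curvature of the determinant line bundle (cf.~\cite[Section 1.4]{Li}). Llarull's
theorem for distance decreasing maps to $S^4$ holds without the spin condition
\cite{CWXZ}. Moreover, infinite K--area implies rational essentialness by a
theorem of Hanke \cite{Ha}, and according to the recent preprint \cite{OA} no
rationally essential manifold, spin or not, has positive scalar curvature. Hence
the left hand side of (\ref{karea}) is finite for each metric with $\scal_g>0$.
We show that it is nevertheless unbounded.

Our use of bordism classes resembles Listing's treatment of the K--area in \cite{Li}. He regards
it as a function on homology classes, which can be studied by addition, by cutting
and pasting, and by passing to associated bundles. In \cite{Li} the manifold is
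fixed and the classes of finite K--area form a subgroup of its homology. Below we
let the manifold and the metric vary subject to $\scal>1$, and the classes which
carry arbitrarily small curvature form a subgroup of a bordism group. The main
task is to find one element of this subgroup with a nonzero Chern number.

\subsubsection*{Sections 1 and 2: Four--manifolds of large K--area}
Section \ref{sec_surgery} shows that the conditions $\scal>1$ and
$\|R^\E\|<\epsilon$ can be preserved together under surgery in codimension at
least three. Section \ref{sec_four} contains the main construction.
\begin{thmA}
For every $\epsilon>0$ there are a closed simply connected Riemannian
$4$--manifold $(M,g)$ and a Hermitian line bundle $\Lb\to M$ with Hermitian
connection such that
\[
\scal_g>1,\qquad \|R^\Lb\|_g<\epsilon,\qquad \ty{c_1(\Lb)^2,[M]}=1 .
\]
\end{thmA}
Oriented manifolds of dimension at most three are spin, so four is the least
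possible dimension. For orbifolds the phenomenon is easy to see. A weighted
projective plane $\CP(a,b,c)$ with two large weights has a metric with
$\scal\geq 2$ and a line bundle of small curvature with $c_1^2=1/abc$. The
difficulty is to cancel its singular points. We do this with other weighted
projective planes and with cyclic quotients of $\overline{\CP}{}^2$ which carry
flat bundles. These quotients are not spin.

\subsubsection*{Section 3: Bordism classes of small curvature}
From dimension five on, the counterexample can be moved to every manifold on
which the Dirac operator does not exclude it.
\begin{thmB}
Let $M^n$, $n\geq 5$, be a closed connected oriented manifold which admits a
metric of positive scalar curvature. Then
\[
\sup_g\ \min\scal_g\cdot\ke(M_g)<\infty
\]
if and only if the universal covering of $M$ is spin.
\end{thmB}
For instance, $\CP^4$ has metrics with $\scal>1$ and arbitrarily large K--area.

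A second application concerns the \emph{stable $2$--systole}, i.e.~the infimum of
the masses of real cycles which represent integral classes of infinite order.
Suppose that $b_2(M^{2m})=1$ and $x^m\neq 0$ for some $x\in H^2(M;\Q)$. If $M$ is
spin, then (\ref{karea}) and the duality of mass and comass bound the stable
$2$--systole of all metrics with $\scal\geq 1$. Sharp systolic bounds for K\"ahler
metrics are proved in \cite{Ts}. In general there is no bound.
\begin{thmC}
For every $m\geq 3$ there is a closed simply connected manifold $M^{2m}$ with
$H_2(M)=\Z\oplus\Z_2$ and $x^m\neq 0$ for the generator $x\in H^2(M;\Z)$, which
admits metrics with $\scal>1$ and arbitrarily large stable $2$--systole.
\end{thmC}

\subsubsection*{Previous results used in the proofs}
The necks in section \ref{sec_surgery} are those of Gromov and Lawson \cite{GL}.
We repeat their construction in order to control the bundle. The preliminary
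flattening of the connection extends \cite[Lemma 3.4.4]{Li} from points to
submanifolds. Proposition \ref{prop_bordism} is the bordism argument of
\cite{GL} (cf.~\cite{RS}) with a bundle carried along. The splitting of a weighted
projective plane in lemma \ref{lem_split} is modelled on symplectic cutting
\cite{Le}. The relation between the three fixed points of a cyclic action on
$\CP^2$ is classical, and it appears as the blow up relation in \cite{KPT}. The
``if'' part of theorem B is Gromov's argument. The preprint \cite{OA} is not used.

\section{Surgery with small curvature}\label{sec_surgery}
Manifolds are oriented and may be disconnected. In order to treat even and odd
dimensions together, $P$ denotes either a point or the circle.
\begin{defn}
Let $M$ be closed. A Hermitian bundle $\E\to M\times P$ is
\emph{$\epsilon$--admissible} if there are a metric $g$ on $M$ with $\scal_g>1$
and a Hermitian connection $\nabla$ on $\E$ whose restriction to every slice
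$M\times\{p\}$ satisfies $\|R^\nabla\|_g<\epsilon$.
\end{defn}
If $P$ is a point, we use the same notion for bundles on orbifolds with isolated
singularities. Note that the pull back by a $C$--Lipschitz map increases the
curvature norm at most by the factor $C^2$.

\begin{lem}\label{lem_neck}
Let $g$ and $\nabla$ be as in the definition, and let $S\subseteq M$ be a closed
submanifold of codimension $q\geq 3$ with induced metric $g_S$ and an orthonormal
frame of its normal bundle. Then for all sufficiently small $\eta>0$ one can
change $g$ and $\nabla$ over $M\setminus S$, within a prescribed neighborhood of
$S$, in such a way that
\begin{enumerate}
\item[(i)] the inequalities $\scal>1$ and $\|R^\nabla\|<\epsilon$ on all slices
remain valid,
\item[(ii)] the end of $M\setminus S$ is the Riemannian product
$(S,g_S)\times S^{q-1}(\eta)\times[0,\infty)$, and the connection on the end is
the pull back of $\nabla_{|S\times P}$.
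\end{enumerate}
The same holds if $S$ is an isolated orbifold point with local group $\Gamma$. In
this case the end is $(S^{q-1}(\eta)/\Gamma)\times[0,\infty)$, with the flat bundle
given by the action of $\Gamma$ on the fiber over $S$.
\end{lem}
\begin{proof}
The normal exponential map identifies a tube around $S$ with
$S\times B^q(\rho_0)$. Let $\pi$ be the projection to $S$ and $r$ the distance to
$S$, and write $g=dr^2+g_r$. The difference of $g$ and the product metric is a
smooth tensor which vanishes along $S$. Hence $r^{-2}g_r$ differs from
$r^{-2}g_S+g_{S^{q-1}}$ by $O(r)$ in the $C^2$--norm of the latter metric, and
\begin{equation}\label{asymp}
\scal_{g_r}=\frac{(q-1)(q-2)}{r^2}+O(r^{-1}),\qquad H_r=\frac{q-1}{r}+O(1),
\end{equation}
where $H_r$ is the mean curvature of the level sets of $r$.

\emph{Step 1: The connection.} Given $\delta>0$, choose a smooth function
$\lambda$ with $0\leq\lambda(r)\leq r$ and $0\leq\lambda'\leq 1+\delta$ which
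vanishes on some interval $[0,\rho]$ and equals $r$ near $\rho_0$. The map
$\Phi(y,v)=(y,\lambda(|v|)v/|v|)$ extends by the identity to $M$. It is homotopic
to the identity and has Lipschitz constant at most $(1+\delta)(1+O(\rho_0))$. If
$\delta$ and $\rho_0$ are small, the pull back of $\nabla$ by
$\Phi\times\mathrm{id}_P$ still has curvature less than $\epsilon$ on all slices.
On $\{r\leq\rho\}$ it is the pull back of $\nabla_{|S\times P}$.

\emph{Step 2: The neck.} We replace $g$ on $\{0<r\leq\rho\}$ by
$\tilde g=ds^2+g_{r(s)}$, $s\geq 0$, where $r(s)=\rho-s$ near $s=0$ and
$|r'|\leq 1$. The map to $(M,g)$ given by $s\mapsto r(s)$ is $1$--Lipschitz and
commutes with $\pi$, so the bound for the bundle is preserved. The formula for the
scalar curvature of a generalized cylinder, applied to $g$ and to $\tilde g$, gives
\begin{equation}\label{scal_neck}
\scal_{\tilde g}=r'^2\,\scal_g+(1-r'^2)\,\scal_{g_r}-2H_r\,r''.
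\end{equation}
By (\ref{asymp}) and $q\geq 3$ we can decrease $\rho$ so that $\scal_{g_r}>1$ and
$\scal_{g_r}-H_r/2r>1$ for $r\leq\rho$. Fix a cut off function $\chi$ which equals
$1$ on $[0,\rho/2]$ and $0$ near $\rho$. For $\eta<\rho/2$ set
$\varphi(r)=\chi(r)\sqrt{\eta/r}$ and solve $r'=-\sqrt{1-\varphi(r)}$. Then
(\ref{scal_neck}) becomes
\[
\scal_{\tilde g}=(1-\varphi)\,\scal_g+\varphi\,\scal_{g_r}+H_r\,\varphi'(r).
\]
This exceeds $1$ for $r\leq\rho/2$, because there $\varphi'=-\varphi/2r$. It exceeds
$1$ on $[\rho/2,\rho]$ if $\eta$ is small, because there $\varphi\to 0$ in $C^1$ as
$\eta\to 0$. The solution reaches $r=\eta$ with $r'=0$ in finite time, and we
continue it by the constant $\eta$. The right hand side of (\ref{scal_neck}) is
affine in $r''$ and exceeds $1$ on both sides of the junction. Thus a local
mollification of $r$ keeps $\scal_{\tilde g}>1$.

\emph{Step 3: The product end.} The end is now a cylinder over $g_\eta$. All
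metrics on the segment from $g_\eta$ to $g_S+\eta^2g_{S^{q-1}}$ have scalar curvature
$(q-1)(q-2)\eta^{-2}+O(\eta^{-1})$, and $\pi$ is $(1+O(\eta))$--Lipschitz for each of
them. We run through this segment slowly along the cylinder. For small $\eta$ this
preserves (i) and gives (ii).

At an orbifold point we work in a chart, where all three steps are
$\Gamma$--equivariant.
\end{proof}

\begin{prop}\label{prop_surgery}
Let $W$ be the trace of a surgery of codimension $q\geq 3$ from $M$ to $M'$ and let
$\E\to W\times P$ be a Hermitian bundle. If $\E$ is $\epsilon$--admissible over $M$,
then it is $\epsilon$--admissible over $M'$.
\end{prop}
\begin{proof}
Let $D$ be the core of the handle and $S=\partial D\subseteq M$. Extend
$\nabla_{|S\times P}$ to a connection over $D\times P$ which on a collar of $S$ is
pulled back from $S\times P$. Choose a metric on $D$ which equals $g_S+dt^2$ on this
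collar. Multiply it by a function $\geq 1$ which equals $1$ near $S$ and is large
outside the collar. For the resulting metric $h$ the curvature is less than
$\epsilon$ on all slices $D\times\{p\}$.

Now choose $\eta$ so small that lemma \ref{lem_neck} applies to the framed sphere
$S$ and $(D,h)\times S^{q-1}(\eta)$ has $\scal>1$. We cut off the end of
$M\setminus S$ and attach this product, with the connection pulled back from
$D\times P$. The result is an $\epsilon$--admissible bundle over $M'$. It is the pull
back of $\E$ by a map $M'\to M\cup D\subseteq W$ which is homotopic to the
inclusion of $M'$.
\end{proof}

\section{Weighted projective planes}\label{sec_four}
In this section $P$ is a point. We fix $\epsilon>0$ and an integer $Q>2/\epsilon$.
We consider closed oriented $4$--orbifolds $Z$ with isolated singularities and a
Hermitian line bundle $\Lb$, and write $c_1^2(Z)$ for the Chern--Weil integral of
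$c_1(\Lb)^2$.

Let $\alpha,\beta$ be integers prime to $p\geq 1$ and regard $\Z_p$ as the group of
$p$th roots of unity. A point of $Z$ has \emph{type} $\ty{\alpha,\beta}_p$ if near
this point $\Lb\to Z$ is the quotient of $\C^2\times\C\to\C^2$ by
\[
\zeta\cdot(u,v;w)=(\zeta^\alpha u,\zeta^\beta v;\zeta w),\qquad\zeta\in\Z_p,
\]
where $\C^2$ has the complex orientation. For $p=1$ this is just a smooth point.
The type is symmetric in $\alpha,\beta$ and depends only on their residues modulo
$p$. Conjugating $u$ and $v$ shows $\ty{-\alpha,-\beta}_p=\ty{\alpha,\beta}_p$.
Conjugating only $u$ shows that a change of orientation turns
$\ty{\alpha,\beta}_p$ into the \emph{opposite} type $\ty{-\alpha,\beta}_p$.

Suppose that $\Lb\to Z$ is $\epsilon$--admissible and that two different points have
opposite types. Apply lemma \ref{lem_neck} to both with the same $\eta$. The map
$(u,v;w)\mapsto(\bar u,v;w)$ induces an orientation reversing isometry between the
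cross sections of the two ends, together with an isomorphism of the flat bundles.
Hence we can truncate the ends and glue them. We say that the two points
\emph{cancel}. The new orbifold is oriented, its line bundle is
$\epsilon$--admissible, and $c_1^2$ is unchanged because the connection is flat on
the necks.

\begin{defn}
A triple $(a,b,c)$ of pairwise coprime positive integers is \emph{realizable} if
there is a connected $Z$ with an $\epsilon$--admissible line bundle such that
$c_1^2(Z)=1/abc$ and $Z$ is smooth away from three marked points of types
\[
\ty{b,c}_a,\qquad\ty{a,c}_b,\qquad\ty{a,b}_c .
\]
\end{defn}
This property does not depend on the order of the entries. Our aim is to realize
$(1,1,1)$.

\begin{lem}\label{lem_base}
A pairwise coprime triple $(a,b,c)$ with $a,b\geq Q$ is realizable.
\end{lem}
\begin{proof}
Consider the ellipsoid
\[
\Sigma=\{z\in\C^3\ |\ |z_1|^2+|z_2|^2+|z_3|^2/Q=1\}
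\]
with the isometric circle action
$\lambda\cdot z=(\lambda^az_1,\lambda^bz_2,\lambda^cz_3)$. Let $Z=\Sigma/S^1$ carry the
quotient metric and let $\Lb=(\Sigma\times\C)/S^1$, where $S^1$ acts on $\C$ by
multiplication. The weights are pairwise coprime, so the action is free away from
the three coordinate circles. These circles give points of the required types.

The ellipsoid is convex, hence its sectional curvature is nonnegative. On tangent
vectors which lie in $\C^2\times\{0\}$, its second fundamental form equals the metric
times $(|z_1|^2+|z_2|^2+|z_3|^2/Q^2)^{-1/2}\geq 1$. Every horizontal space is a
$4$--dimensional subspace of $\R^6$, so it meets $\C^2\times\{0\}$ in at least a plane.
This plane has sectional curvature at least $1$. By O'Neill's formula, $Z$ has
nonnegative sectional curvature and at each point a plane of curvature at least
$1$. Therefore $\scal_Z\geq 2$.

Set $\theta_j=x_j\,dy_j-y_j\,dx_j$ for $z_j=x_j+iy_j$, and
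\[
A=\frac{\theta_1}{a}+\frac{\theta_2}{b}+\frac{\theta_3}{cQ}.
\]
This form is invariant, and on $\Sigma$ it takes the value $1$ on the generator of
the action. Hence $d-iA$ is a Hermitian connection on $\Lb$. Its curvature is
$-i\,dA$ with
\[
dA=\frac2a\,dx_1\wedge dy_1+\frac2b\,dx_2\wedge dy_2+\frac{2}{cQ}\,dx_3\wedge dy_3 .
\]
Each coefficient is at most $2/Q$, which gives $\|R^\Lb\|\leq 2/Q<\epsilon$. The solid
ellipsoid has volume $\pi^3Q/6$, so by Stokes' theorem
\[
c_1^2(Z)=\frac{1}{(2\pi)^3}\int_\Sigma A\wedge dA\wedge dA
=\frac{1}{(2\pi)^3}\cdot\frac{48}{abcQ}\cdot\frac{\pi^3Q}{6}=\frac1{abc}.\qedhere
\]
\end{proof}
The lemma makes no assumption on the size of $c$. This is the reason for using an
ellipsoid instead of the round sphere, and it is needed below.

\begin{lem}\label{lem_split}
Let $a,b,c$ be pairwise coprime and let $d=a+b$ be prime to $c$. If $(a,d,c)$ and
$(d,b,c)$ are realizable, then $(a,b,c)$ is realizable.
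\end{lem}
\begin{proof}
Let $Z_1$ and $Z_2$ realize the two triples. Let $\Z_c$ act on $\CP^2$ by
\[
\zeta\cdot[z_0:z_1:z_2]=[z_0:\zeta^az_1:\zeta^{-b}z_2]
\]
and on the fiber of the trivial line bundle by multiplication with $\zeta$. Since
$a,b,d$ are prime to $c$, the action is free away from the three coordinate points.
The tangential weights at these points are $(a,-b)$, $(-a,-d)$ and $(b,d)$. Let $Y$
be the quotient with reversed orientation. Its line bundle is flat, and a multiple
of the Fubini--Study metric has $\scal>1$. Thus the bundle is
$\epsilon$--admissible and $c_1^2(Y)=0$.

We have $d\equiv b$ mod $a$, $d\equiv a$ mod $b$ and $b\equiv-a$ mod $d$. Hence the nine
marked points have the following types:
\[
\begin{array}{c|c|ccc}
Z_1&\ty{b,c}_a&\ty{a,c}_d&\ty{a,d}_c&\\[2pt]
Z_2&\ty{a,c}_b&\ty{-a,c}_d&&\ty{b,d}_c\\[2pt]
Y&\ty{a,b}_c&&\ty{-a,d}_c&\ty{-b,d}_c
\end{array}
\]
The two points in each of the last three columns cancel. We obtain a connected
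orbifold $Z$ with an $\epsilon$--admissible line bundle. Its remaining marked points
have the required types, and
\[
c_1^2(Z)=\frac1{adc}+\frac1{dbc}=\frac1{abc}.\qedhere
\]
\end{proof}

Repeated splitting makes the weights large. It remains to arrange the splittings
in such a way that the coprimality condition is never violated.

\begin{prop}\label{prop_real}
The triple $(a,b,1)$ is realizable for all coprime positive integers $a,b$.
\end{prop}
\begin{proof}
\emph{Claim:} If $p>2Q$ is a prime and $a,b<2Q$ are coprime, then $(a,b,p)$ is
realizable.

We use downward induction on $a+b$. If $\max\{a,b\}\geq Q$, two entries are at least
$Q$ and lemma \ref{lem_base} applies. Otherwise $d=a+b<2Q$ is prime to $p$. The pairs
$(a,d)$ and $(d,b)$ satisfy the assumption of the claim and have larger sums, so
lemma \ref{lem_split} proves the claim.

Now let $a\leq b$ be coprime. For $c=1$ the coprimality condition of lemma
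\ref{lem_split} always holds.

\emph{Case 1: $Q\leq a$.} This is lemma \ref{lem_base}.

\emph{Case 2: $a<Q\leq b$.} Set $b_i=b+ia$. By Dirichlet's theorem on arithmetic
progressions, $b_j$ is a prime greater than $2Q$ for some $j\geq 0$. The claim,
applied to the pair $(a,1)$, shows that $(a,b_j,1)$ is realizable. The triples
$(b_{i+1},b_i,1)$ with $i\geq 0$ are realizable by case 1. Hence by lemma
\ref{lem_split}, if $(a,b_{i+1},1)$ is realizable, so is $(a,b_i,1)$. We descend from
$i=j$ to $i=0$.

\emph{Case 3: $b<Q$.} There are finitely many such pairs, and we use downward
induction on $a+b$. Each of the pairs $(a,a+b)$ and $(b,a+b)$ belongs to case 2, or
to case 3 with a larger sum. Lemma \ref{lem_split} completes the proof.
\end{proof}

\begin{proof}[Proof of theorem A]
An orbifold which realizes $(1,1,1)$ is a closed connected smooth $4$--manifold with
an $\epsilon$--admissible line bundle and $c_1^2=1$. Its fundamental group can be
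killed by surgeries on circles, which have codimension three. The line bundle
extends over the traces, so $c_1^2$ is unchanged and proposition
\ref{prop_surgery} applies.
\end{proof}

\section{Bordism classes of small curvature}\label{sec_bordism}
Let $X$ be a simply connected space of CW type with a Hermitian bundle on
$X\times P$. A map $\phi:M\to X$ from a closed manifold is called
$\epsilon$--admissible if the induced bundle on $M\times P$ is. In the oriented
bordism group of $X$ we consider
\[
\A_n(X):=\{\theta\in\Omega_n(X)\ |\ \theta\text{ has an $\epsilon$--admissible
representative for all }\epsilon>0\}.
\]
Admissibility is preserved by disjoint union and by change of orientation, so
$\A_n(X)$ is a subgroup. If $F$ has positive scalar curvature, then every class of
the form $[F\times N\to N\to X]$ belongs to $\A_*(X)$, because we can shrink $F$ and
enlarge $N$. We need two choices of $X$. The first is $\CP^\infty$ with its universal
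line bundle, where $P$ is a point. The second is the mapping space
$\mathrm{Map}(P,\BSU(m))$, with the bundle induced by evaluation.

\begin{lem}\label{lem_Nk}
For $k\geq 2$ let $N_k=\CP^2\times(\CP^1)^{k-2}$ and let $\Lb\to N_k$ be the tensor
product of the hyperplane bundles. Then $[N_k,\Lb]\in\A_{2k}(\CP^\infty)$, and
$x=c_1(\Lb)$ satisfies $\ty{x^k,[N_k]}=k!/2$.
\end{lem}
\begin{proof}
The signature and $c_1^2$ give an isomorphism $\Omega_4(\CP^\infty)\cong\Z^2$. We add
to the manifold of theorem A disjoint copies of $\pm\CP^2$ with the trivial bundle
until the signature is $1$. The result is an $\epsilon$--admissible representative
of $[N_2,\Lb]$. For $k>2$ we multiply it with large round spheres. The value of $x^k$
follows from the multinomial formula.
\end{proof}

\begin{prop}\label{prop_sphere}
Let $n\geq 5$, choose $P$ such that $n+\dim P=2m$ is even, and set
$X=\mathrm{Map}(P,\BSU(m))$. Then every element of $\pi_n(X)$ has a positive multiple
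whose bordism class lies in $\A_n(X)$.
\end{prop}
\begin{proof}
There is an isomorphism of modules
$\Omega_*(X)\otimes\Q\cong H_*(X;\Q)\otimes\Omega_*$, and $\Omega_*\otimes\Q$ is the
polynomial ring on the classes $[\CP^{2j}]$ (cf.~\cite{CF}). Hence the kernel of
$\Omega_n(X)\otimes\Q\to H_n(X;\Q)$ is spanned by classes
$[\CP^{2j}\times N\to N\to X]$ with $j>0$, and it lies in $\A_n(X)\otimes\Q$. It
therefore suffices to show that the image $V$ of $\A_n(X)\otimes\Q$ in $H_n(X;\Q)$
contains all spherical classes. Products of classes of positive degree vanish on
spheres. Thus it is enough to prove that any $u\in H^n(X;\Q)$ which vanishes on $V$
is a sum of such products.

Let $\Lambda=\{v\in\Z^m\ |\ \sum v_i=0\}$ and let $\sigma_2,\ldots,\sigma_m$ be the
elementary symmetric polynomials on $\Lambda\otimes\Q$. They are algebraically
independent, and their differentials are linearly independent at a generic point.

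Suppose first that $n=2m$. Then $u=f(c_2,\ldots,c_m)$ for a polynomial $f$. For
$v\in\Lambda$ the construction $\Lb\mapsto\bigoplus\Lb^{v_i}$ is given by a map
$\CP^\infty\to X$, and it multiplies the curvature norm by $\max|v_i|$. By lemma
\ref{lem_Nk}, the bundle $\bigoplus\Lb^{v_i}\to N_m$ defines an element of $\A_n(X)$.
The value of $u$ on it is $f(\sigma_2(v),\ldots,\sigma_m(v))\cdot m!/2$. This vanishes
for all $v$, so $u=0$.

Now suppose that $n=2m-1$, hence $m\geq 3$. Rationally $\BSU(m)$ is a product of
Eilenberg--MacLane spaces. Therefore $H^*(X;\Q)$ is the free graded commutative
algebra on classes $c_j$ and $y_j$, $2\leq j\leq m$, where $c_j+y_jt$ is the $j$th
Chern class of the bundle on $X\times P$ and $t$ generates $H^1(P)$. Write
\[
u=\sum_jf_j(c_2,\ldots,c_m)\,y_j+u',
\]
where each term of $u'$ contains at least three factors $y_j$. Let $\mathcal{K}$ be a
line bundle on $S^1\times P$ with Chern class $st$, where $s$ generates $H^1(S^1)$.
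Every connection on $\mathcal K$ is flat on the slices $S^1\times\{p\}$. By lemma
\ref{lem_Nk}, the bundles
\[
\bigoplus_i\Lb^{v_i}\otimes\mathcal K^{w_i}\longrightarrow
(N_{m-1}\times S^1)\times P,\qquad v,w\in\Lambda,
\]
define elements of $\A_n(X)$. Their Chern roots are $v_ix+w_ist$. Hence $c_j$ pulls
back to $\sigma_j(v)x^j$, the class $y_j$ pulls back to
$(d\sigma_j)_v(w)\,x^{j-1}s$, and $u'$ pulls back to zero. We conclude
$\sum_jf_j(\sigma_2,\ldots,\sigma_m)\,d\sigma_j=0$. This forces $f_j=0$ for all $j$,
i.e.~$u=u'$.
\end{proof}

The next proposition passes from a bordism class to a given manifold.

\begin{prop}\label{prop_bordism}
Let $M^n$, $n\geq 5$, be closed and connected with fundamental group $\pi$, and let
$\phi:M\to X$ be a map for which
\begin{equation}\label{onto}
(\phi_*,w_2):\pi_2(M)\to\pi_2(X)\oplus\Z_2
\end{equation}
is surjective. Suppose that $M$, with $\phi$ and the classifying map of its universal
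covering, is bordant over $X\times\mathrm B\pi$ to a manifold $M_0$ whose map to $X$ is
$\epsilon$--admissible. Then $\phi$ is $\epsilon$--admissible.
\end{prop}
\begin{proof}
Let $W$ be the bordism. We make $W$ connected by surgery in its interior. The map
$\pi_1(W)\to\pi$ is onto, and its kernel is normally generated by finitely many
elements because $\pi$ is finitely presented. Since $W$ is oriented and $X$ is simply
connected, these elements can be killed by surgeries over $X\times\mathrm B\pi$. Then
$\pi_1(M)\to\pi_1(W)$ is an isomorphism.

The cokernel of $\pi_2(M)\to\pi_2(W)$ is now $\pi_2(W,M)$, which is a finitely
generated $\Z[\pi]$--module by the relative Hurewicz theorem. By (\ref{onto}) its
generators can be represented by elements of $\pi_2(W)$ which vanish in $\pi_2(X)$
and on which $w_2$ vanishes. As $\dim W\geq 6$, these are given by disjoint embedded
spheres with trivial normal bundle. Surgery on them is possible over
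$X\times\mathrm B\pi$, preserves $\pi_1$ and divides $\pi_2(W)$ by the submodule which
they generate. Afterwards $(W,M)$ is $2$--connected.

By \cite{Wa}, a $2$--connected pair $(W,M)$ with $\dim W\geq 6$ has a handle
decomposition relative to $M$ without handles of index at most $2$. Seen from $M_0$,
all handles have index at most $n-2$. A handle of index $0$ adds a sphere on which
the map to $X$ is null homotopic, and such a map is $\epsilon$--admissible. The other
handles are surgeries of codimension at least three, so proposition
\ref{prop_surgery} applies.
\end{proof}

\begin{proof}[Proof of theorem B]
Choose $P$, $m$ and $X$ as in proposition \ref{prop_sphere}, and suppose that the
universal covering of $M$ is not spin. Then $w_2$ is nontrivial on $\pi_2(M)$. Since
$\BSU(m)$ is $3$--connected, $X$ is $2$--connected, and (\ref{onto}) is surjective for
every $\phi$.

There is an $\mathrm{SU}(m)$--bundle on $S^{2m}$ with $c_m\neq 0$. Its pull back by a
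map $S^n\times P\to S^{2m}$ of degree one defines an element of $\pi_n(X)$. The Chern
number $c_m$ is additive on $\Omega_n(X)$. Hence proposition \ref{prop_sphere} gives a
map $\psi:S^n\to X$ with nonzero Chern number and $[S^n,\psi]\in\A_n(X)$. Let
$\phi:M\to X$ be the composition of $\psi$ with the map $M\to S^n$ which collapses the
complement of a ball. The induced bundle $\E\to M\times P$ satisfies
$\ty{c_m(\E),[M\times P]}\neq 0$.

Given $\epsilon>0$, let $N\to X$ be an $\epsilon$--admissible representative of
$[S^n,\psi]$. Since $M=M\#S^n$, the pair $(M,\phi)$ is bordant over
$X\times\mathrm B\pi$ to $M_0=M\sqcup N$, where $M$ is mapped to a point of $X$ and $N$
to a point of $\mathrm B\pi$. The map $M_0\to X$ is $\epsilon$--admissible because $M$
admits positive scalar curvature. By proposition \ref{prop_bordism} there are a metric
$g$ on $M$ with $\scal_g>1$ and a connection on $\E$ with curvature less than
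$\epsilon$ on all slices. If $P=S^1$, the remaining components of the curvature tend
to zero as the circle becomes long. In both cases $\ke(M_g)>1/\epsilon$.

For the converse we recall Gromov's argument. Suppose that the universal covering of
$M$ is spin and $\scal_g>0$. Then $M'=M\times P$, with any product metric, has the same
two properties. Let $\E\to M'$ be a bundle with
$\|R^\E\|<\min\scal_g/(4m(2m-1))$. By the Lichnerowicz formula, the twisted Dirac
operator on the universal covering has no $L^2$--kernel. Atiyah's $L^2$--index theorem
\cite{At} gives $\ty{\mathrm{ch}(\E),\widehat{\mathbf A}(M')\cap[M']}=0$. On the other
hand, to a bundle with a nonzero Chern number one can associate a bundle for which
this pairing is nonzero, at the cost of a factor $m^2$ in the curvature norm
\cite[Propositions 1.1.2 and 1.2.1]{Li}. Hence (\ref{karea}) holds with
$c(n)=4m^3(2m-1)$.
\end{proof}

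\begin{proof}[Proof of theorem C]
The homomorphism $(x,w_2):\pi_2(N_m)\to\Z\oplus\Z_2$ takes the value $(1,1)$ on a line
in $\CP^2$ and the value $(1,0)$ on a factor $\CP^1$, so it is surjective. As
$2m\geq 6$, its kernel can be killed by surgeries on $2$--spheres over $\CP^\infty$.
This gives a simply connected manifold $M$ with a line bundle $\Lb$ such that
$[M,\Lb]=[N_m,\Lb]$ and $(c_1(\Lb),w_2):H_2(M)\to\Z\oplus\Z_2$ is an isomorphism. In
particular $x=c_1(\Lb)$ generates $H^2(M;\Z)$ and $x^m\neq 0$.

By lemma \ref{lem_Nk} and proposition \ref{prop_bordism}, $\Lb\to M$ is
$\epsilon$--admissible for every $\epsilon>0$. For the corresponding metric, $x$ is
represented by a closed form of comass less than $\epsilon/2\pi$. The integral of this
form over an integral class of infinite order is a nonzero integer. Hence the stable
$2$--systole is at least $2\pi/\epsilon$.
\end{proof}

\begin{rem}
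Two related questions are not decided here. The manifolds in theorem A depend on
$\epsilon$, and we do not know whether $\min\scal_g\cdot\ke(M_g)$ can be unbounded on a
single $4$--manifold. Moreover, the construction produces connections of small
curvature, but no area decreasing maps to a sphere. Hence it does not settle whether
Llarull's theorem for area decreasing maps needs the spin condition.
\end{rem}

\end{document}
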